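# Sobolev stability of flat three-tori and of Euclidean three-space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that normalized three-tori with almost nonnegative scalar curvature subconverge to flat tori in a $W^{1,p}$ sense for every finite $p$. This is a form of Gromov's torus stability conjecture. We prove the same for asymptotically flat three-manifolds of small mass. Off a set of small boundary area, the Lee–Naber–Neumayer distances $d_p$ of the whole manifold converge to the flat ones. No entropy, Ricci or isoperimetric bound is assumed. With an isoperimetric bound, no set has to be removed.

## 1. Introduction

A torus with scalar curvature $R\ge0$ is flat. An asymptotically flat three-manifold with $R\ge0$ and zero mass is Euclidean. Gromov [G] conjectured that suitably normalized tori with $R\ge-\varepsilon$ subconverge to flat tori, as $\varepsilon\to0$, in a weak sense of Sobolev type. The corresponding problem for small mass is surveyed in [So2].

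Kazaras and Xu [KX1, KX2] showed that Riemannian distances need not converge in either problem, because thin "drawstrings" create shortcuts. This disproved the intrinsic flat formulations in [So1, Conjectures 7.1 and 10.1]. Lee, Naber and Neumayer [LNN] proposed using instead
$$d_p^M(x,y)=\sup\{|\psi(x)-\psi(y)|:\ \|\nabla\psi\|_{L^p(M)}\le1\},\qquad 3<p<\infty .$$
For $p=\infty$ this is the Riemannian distance.

The best previous results known to me are the following.

* [LNN] proves $d_p$ stability of tori in all dimensions, assuming almost Euclidean entropy, $\nu\ge-\delta(n,p)$.
* Dong and Song [DS] prove stability for small mass after removing a set of small boundary area. Wang and Zhang [WZ] extend this to all dimensions. Distances are measured inside the remaining region, so shortcuts through the removed set are not controlled.
* Bryden and Chen [BC] prove Dong–Song convergence for a class of three-tori with systolic and Cheeger bounds. Sobolev stability is known for warped products [KX1].
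* Stronger convergence holds under integral or pointwise Ricci bounds [ABK, KKL, BX].

### Results

We write $|\cdot|$ for volume or area, and $R^\pm=\max(\pm R,0)$.

**Definition.** Let $X$ be $\mathbb R^3$ or a flat three-torus. We say that $(M_i,g_i)\to X$ *in the Sobolev sense* if there are open sets $\Omega_i\subset M_i$ with compact complement, and embeddings $U_i:\Omega_i\to X$, with the following properties.

**(a)** $|\partial\Omega_i|\to0$, $\;|X\setminus U_i(\Omega_i)|\to0$, and $\sup_{\Omega_i}|U_i^*g_X-g_i|\to0$.

**(b)** For each $\phi\in C_c^\infty(X)$ there are Lipschitz functions $\phi_i$ on $M_i$ with $\sup_{\Omega_i}|\phi_i-\phi\circ U_i|\to0$ and
$$\|d\phi_i-1_{\Omega_i}\,d(\phi\circ U_i)\|_{L^p(M_i)}\to0\qquad\text{for all }2\le p<\infty .$$

**(c)** For all $3<p<\infty$ and $L>0$,
$$\sup_{x,y\in\Omega_i}\big|\min(d_p^{M_i}(x,y),L)-\min(d_p^X(U_ix,U_iy),L)\big|\to0 .$$

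Property (a) is of Dong–Song type. Properties (b) and (c) involve all of $M_i$. They say that the removed set contains no $W^{1,p}$ shortcut.

**Theorem A.** *Let $(M_i,g_i)$ be three-tori with $\|R^-\|_{L^2}\to0$. Suppose that, for a fixed $\Lambda$:*

* *(N1) $|M_i|\le\Lambda$;*
* *(N2) every homologically nontrivial closed oriented embedded surface has area at least $1/\Lambda$;*
* *(N3) $H^1(M_i;\mathbb Z)$ has a basis represented by closed forms of $L^2$ norm at most $\Lambda$.*

*Then a subsequence converges in the Sobolev sense to a flat torus $X$. Moreover, there are Lipschitz homotopy equivalences $F_i:M_i\to X$ with*
$$\int_{M_i}|F_i^*g_X-1_{\Omega_i}g_i|^p\to0\qquad\text{for all }1\le p<\infty .$$

Asymptotic flatness means one end, $g-\delta=O_2(|x|^{-\tau})$ with $\tau>1/2$, and $R\in L^1$. No uniformity in $i$ is assumed. An *exterior region* has compact, possibly empty, minimal boundary and contains no other closed minimal surface.

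**Theorem B.** *Let $(M_i,g_i)$ be complete asymptotically flat three-manifolds with $R\ge0$ and ADM masses $m_i\to0$. Suppose each is an exterior region or is diffeomorphic to $\mathbb R^3$. Then $M_i\to\mathbb R^3$ in the Sobolev sense.*

**Theorem C.** *Suppose that, for a fixed $\Lambda$, all bounded regions $E\subset M_i$ satisfy*
$$\min(|E|,|M_i\setminus E|)^{2/3}\le\Lambda\,|\partial E\setminus\partial M_i| .$$

1. *If the $M_i$ are three-tori of unit volume with $\|R^-\|_{L^2}\to0$, then along a subsequence $(M_i,d_p,\mathrm{vol})$ converges to $(X,d_p,\mathrm{vol})$ for a flat torus $X$. The convergence is in the measured Gromov–Hausdorff sense and holds for all $3<p<\infty$.*
2. *If the $M_i$ are as in Theorem B, the same holds in the pointed sense with $X=\mathbb R^3$, for any choice of base points.*

The range of $p$ is optimal, since drawstrings give counterexamples for $p=\infty$. A set must be removed in Theorems A and B, since a well of depth $1$ and width $\varepsilon$ has $d_p$-depth of order $\varepsilon^{-2/p}$.

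Conditions (N1)–(N3) are the normalization. For flat tori they express precompactness, and they do not exclude wells, bubbles or drawstrings. Condition (N2) follows from a lower bound on Sormani's invariant minA. Condition (N3) follows from (N1) and a lower bound on the stable 1-systole, and it is necessary for the conclusion of Theorem A. I do not know whether it follows from the other hypotheses of that theorem. Theorem C assumes neither (N2) nor (N3).

### Method

The aim of raising gradient integrability comes from Mazurowski and Yao [MY1]. They integrate a Gauss–Bonnet formula over the levels of a $p$-harmonic function to obtain a first-order quantity. They then use a reverse Hölder inequality to push the integrability of the gradient past the exponent $3$. This upgrades convergence in measure to strong convergence. Their reverse Hölder inequality comes from a bi-Lipschitz bound, which we do not have.

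We use a function whose levels are Gromov's $\mu$-bubbles (used for weak limits also in [MY2]). A similar first-order identity forces near equality in Gauss–Bonnet on most levels. That near equality itself gives a reverse Hölder inequality, with every exponent. We then discard the remaining levels by reparametrization. The two-dimensional tools are the Moser–Trudinger and Brezis–Merle inequalities, which [KX1] used for warped products.

We often omit the index $i$.

## 2. A function whose levels are $\mu$-bubbles

Let $\hat M$ and a smooth function $w$ on it be of one of two kinds.

* **(T)** $\hat M\cong T^2\times\mathbb R$ is an infinite cyclic cover of a three-torus $M$, with deck generator $\tau$, and $w\circ\tau=w+1$. The parameter $t$ ranges over $\mathbb R$. Put $I=[0,1]$ and $\chi_0=0$. Invariant quantities are integrated over $M$.
* **(E)** $\hat M\cong\mathbb R^3$ is asymptotically flat, $t$ ranges over $I=[r_1,r_2]$, and $w$ equals a constant greater than $r_2$ near infinity. Put $\chi_0=2$.

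Constants in this section may depend on the metric and on $w$. Consider
$$\mathcal F_t(E)=\operatorname{Per}(E)+\int_{E\triangle\{w<t\}}|w-t| .$$
These are the level-set problems of Rudin–Osher–Fatemi total variation denoising.

In case (E), intersecting $E$ with a large coordinate ball does not increase $\mathcal F_t$, because large spheres are mean convex.

In case (T), extend the unit normal of a regular level of $w$ to a compactly supported vector field of length at most $1$. By the divergence theorem, deleting the part $E'$ of $E$ above any translate of this level raises the perimeter by at most $C|E'|$. For a high translate, the integral drops by more. Similarly, we may fill in everything below a low translate.

Hence minimizers $E_t$ with compact boundary exist. By regularity theory [Ma] they are open sets with smooth boundary, of outward mean curvature $H=t-w$. In case (T) we choose them with $E_{t+1}=\tau E_t$. For $s<t$, comparison with $E_s\cap E_t$ and $E_s\cup E_t$ gives $(t-s)|E_s\setminus E_t|\le0$. Thus $E_s\subset E_t$.

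Let $x\in\partial E_s$ and $y\in\partial E_t$ realize the distance $d$ between the two boundaries. The second variation of length, or the touching principle if $d=0$, gives $H(y)-H(x)\le Cd$. Since $w$ is Lipschitz,
$$\operatorname{dist}(\partial E_s,\partial E_t)\ge c\,(t-s).\tag{1}$$

Suppose we are given components $C_t$ of $E_t$ that increase with $t$. In case (T), take the component containing the lower end. In case (E) they are chosen in Section 6. Let $D_t$ be obtained from $C_t$ by filling in the bounded components of its complement, and put $\Sigma_t=\partial D_t$. The sets $D_t$ increase with $t$.

Every closed connected surface in $\hat M$ separates, so $\Sigma_t$ is a single component of $\partial E_t$. In case (T) it maps to $T^2$ with degree one. In both cases, therefore, $\chi(\Sigma_t)\le\chi_0$.

Define $f(x)=\inf\{t:x\in D_t\}$, with $f=r_2$ outside $D_{r_2}$ in case (E). By (1), $f$ is Lipschitz and equals $t$ on $\Sigma_t$. In case (T), $f\circ\tau=f+1$.

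**Lemma 1.** *For almost every $t$, the set $f^{-1}(t)$ agrees with $\Sigma_t$ up to zero area, and $\nabla f=e^v\nu$ almost everywhere on $\Sigma_t$ for a smooth function $v$. The Gauss curvature of $\Sigma_t$ satisfies*
$$K+\Delta_\Sigma v=P+Q,\tag{2}$$
*where*
$$P=|\nabla^\Sigma v|^2+\tfrac12|\mathring A|^2+\tfrac12R^+,\qquad Q=\tfrac34(f-w)^2+\partial_\nu(f-w)-\tfrac12R^- .$$

*Proof.* By the coarea formula, for almost every $t$ the function $f$ is differentiable with nonzero gradient at almost every point of $f^{-1}(t)$. Such a point is a limit of points with $f<t$ and of points with $f>t$, so it lies on $\Sigma_t$. Fix such a $t$ at which also $|E_s\setminus E_t|=O(s-t)$ as $s\downarrow t$. This holds almost everywhere, by monotonicity.

By regularity theory, $\partial E_s$ converges smoothly to $\partial E_t$, with multiplicity one. The surface $\Sigma_s$ passes within $O(s-t)$ of any point of $\Sigma_t$ where $\nabla f\neq0$. So it is the normal graph over $\Sigma_t$ of a function $\varphi_s\geq0$ with $\|\varphi_s\|_{L^1}=O(s-t)$.

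Subtracting the two mean curvature equations gives $L_s\varphi_s=s-t$, where the linear elliptic operators $L_s$ converge smoothly to
$$L=-\Delta_\Sigma-|A|^2-\operatorname{Ric}(\nu,\nu)+\partial_\nu w .$$
By elliptic estimates, $\varphi_s/(s-t)$ subconverges smoothly to some $N\ge0$ with $LN=1$. At a zero of $N$ we would have $LN\le0$, so $N>0$. Differentiating $f(\exp(\varphi_s\nu))=s$ gives $\partial_\nu f=1/N$ almost everywhere.

Put $v=-\log N$. Divide $LN=1$ by $N$ and use the Gauss equation
$$|A|^2+\operatorname{Ric}(\nu,\nu)=\tfrac12R+\tfrac12|\mathring A|^2+\tfrac34H^2-K .$$
This gives (2). ∎

By Gauss–Bonnet, the measurable function
$$\delta(t):=2\pi\chi_0-\int_{\Sigma_t}Q=\int_{\Sigma_t}P+2\pi\big(\chi_0-\chi(\Sigma_t)\big)\tag{3}$$
is nonnegative. Integrating in $t$ gives the first-order identity
$$\int_I\delta\,dt+\int\Big[\tfrac34(f-w)^2|\nabla f|+\langle\nabla f,\nabla(f-w)\rangle\Big]=2\pi\chi_0|I|+\tfrac12\int R^-|\nabla f| .\tag{4}$$

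## 3. The reverse Hölder inequality

We use two classical facts on compact surfaces. Both are uniform over compact families of metrics.

* **Moser–Trudinger.** If $\|\nabla v_k\|_2\to0$ and $\bar v_k$ is the mean of $v_k$, then $e^{r(v_k-\bar v_k)}\to1$ in every $L^q$, $q<\infty$, for every real $r$.
* **Brezis–Merle [BM].** If a positive measure $\mu$ has mass $m$ and $0\le rm\le4\pi-\epsilon$, then $\exp\big(\frac r{2\pi}\int|\log d(\cdot,y)|\,d\mu(y)\big)$ has integral at most $C_\epsilon$.

**Lemma 2.** *Let $(\Sigma_k,\gamma_k)$ be closed surfaces, and let $v_k$ be smooth functions with $\int|\nabla v_k|^2\to0$. Assume one of the following.*

* *The $\Sigma_k$ are spheres, and $\int|K+\Delta v_k-\lambda_ke^{v_k}|\to0$ for some constants $\lambda_k>0$.*
* *The $\Sigma_k$ are tori with areas bounded below, and $\int|K+\Delta v_k|\to0$. There are continuous $\zeta_k\ge0$ with $\int_{\Sigma_k}\zeta_k$ bounded and $\int_c\zeta_k\ge1$ for every noncontractible loop $c$.*

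*Then:*

1. *For every $q\ge1$, $\;\operatorname{avg}(e^{qv_k})/(\operatorname{avg}e^{v_k})^q\to1$.*
2. *Suppose $\int e^{v_k}$ and $\operatorname{avg}e^{v_k}$ are bounded. If $|\xi_k|\le1$ and $\int|\nabla\xi_k|^2e^{-v_k}\to0$, then $\inf_c\int|\xi_k-c|\,e^{v_k}\to0$.*

*Proof.* We may pass to subsequences. We claim that $\gamma=e^{2\sigma}\gamma_0$, where $\gamma_0$ lies in a compact family of constant curvature metrics and $dA/|\Sigma|$ has density bounded in $L^4(dA_0)$.

Grant the claim, and let $\bar v$ be the $\gamma_0$-mean of $v$. The Dirichlet integral is conformally invariant, so Moser–Trudinger gives $\operatorname{avg}e^{q(v-\bar v)}\to1$. This proves assertion 1. For assertion 2,
$$\Big(\int|\nabla\xi|_0\,dA_0\Big)^2\le\int|\nabla\xi|^2e^{-v}\,dA\int e^v\,dA_0\to0 .$$
So $\xi$ is close to a constant in $L^1(dA_0)$, hence in $L^2(dA_0)$. The measure $e^vdA$ has density bounded in $L^2(dA_0)$, and assertion 2 follows.

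To prove the claim, put $\omega=(K+\Delta v)\,dA$.

*Spheres.* Let $\mu_k=\lambda_ke^{v}dA$. Then $\omega_k$ has total mass $4\pi$, and $\omega_k-\mu_k\to0$ in total variation. Identify $\Sigma_k$ conformally with $\mathbb C\cup\{\infty\}$. After a dilation and a translation,
$$\max_z\mu_k(B(z,1))=\mu_k(B(0,1))=1 .$$
Let $\gamma_0$ be the unit round metric. Using chordal distance, put
$$\psi_k(x)=\frac1{2\pi}\int\log\frac2{|x-y|}\,d\omega_k(y).$$
Since $\omega=(1-\Delta_0(\sigma-v))\,dA_0$, the function $\sigma-v-\psi_k$ is constant. Therefore
$$\mu_k=b_k\,e^{2\psi_k+3(v-\bar v)}dA_0$$
for constants $b_k>0$.

Along a subsequence $\mu_k\rightharpoonup\mu$ and $\psi_k\to\psi$ in $L^1$, where $\psi$ is the potential of $\mu$. Unit discs have $|\omega_k|$-mass at most $1+o(1)$. By Brezis–Merle, $e^{12|\psi_k|}$ is bounded in $L^1_{\rm loc}(\mathbb C)$. Thus $e^{2\psi_k+3(v-\bar v)}\to e^{2\psi}$ in $L^2_{\rm loc}(\mathbb C)$, and the normalization gives $b_k\to b\in(0,\infty)$.

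On $\mathbb C$ we get $1-\Delta_0\psi=be^{2\psi}$. So $be^{2\psi}\gamma_0$ is a smooth conformal metric on $\mathbb C$ with curvature $1$ and finite area. By the theorem of Chen and Li [CL], every such metric has area $4\pi$. Hence $\mu(\{\infty\})=0$, and $\mu$ has no atoms. Brezis–Merle on small discs now bounds $e^{r|\psi_k|}$ in $L^1(S^2)$ for every $r$. This proves the claim.

*Tori.* Choose $\gamma_0$ flat with systole $1$. Then $\Sigma$ is the quotient of the cylinder $\mathbb R/\mathbb Z\times\mathbb R$ by a translation $(\theta,\ell)$ with $\ell\ge\sqrt3/2$. We have $-\Delta_0(\sigma-v)\,dA_0=\omega$. The Green function is
$$g_0(y)-\frac1{2\pi}\sum_{n\in\mathbb Z}\log\big|1-e^{2\pi(\sqrt{-1}\,(x+n\theta)-|y+n\ell|)}\big| ,$$
where $g_0$ is the Green function of a circle of length $\ell$, so that $|g_0'|\le1/2$. The terms of the sum decay exponentially away from their poles.

Let $s(y)$ be the mean of $\sigma$ on the circle at height $y$. Let $S_y$ be the band between heights $y-1$ and $y+1$. The formula, Brezis–Merle and Moser–Trudinger give, uniformly in $y$ and $\ell$,
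$$\int_{S_y}|\nabla\sigma|_0\,dA_0\le\eta_k\to0,\qquad\int_{S_y}e^{8|\sigma-s(y)|}\,dA_0\le C .\tag{5}$$

Thus $s$ varies by at most $\eta_k$ across a band, and $\sigma\ge s(y)-2\eta_k$ on at least half of the circles in $S_y$. These circles are noncontractible, so $\int_{S_y}\zeta\,dA\ge e^{s(y)-2\eta_k}$. Integrating in $y$ gives $\int_0^\ell e^s\,dy\le C$.

Put $a=\max e^s$. By (5), $|\Sigma|\le C\int_0^\ell e^{2s}\le Ca$, so $a$ is bounded below. The slow variation of $s$ gives
$$C\ge\int_0^\ell e^s\,dy\ge c\,a\min(\ell,1/\eta_k).$$
So $\ell$ and $a$ are bounded above, and (5) proves the claim. ∎

**Lemma 3 (discarding levels).** *Let $f_i$ be functions as in Section 2, on a sequence of manifolds, with $I$ fixed. Suppose that:*

* *$|\Sigma_t|\ge c>0$;*
* *$a_i(t)=\int_{\Sigma_t}e^v$ converges in $L^1(I)$ to a bounded function $a$;*
* *for each $q\ge1$, the ratio $\operatorname{avg}_{\Sigma_t}(e^{qv})/(\operatorname{avg}_{\Sigma_t}e^v)^q$ tends to $1$ in measure on $I$.*

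*Then there are nondecreasing Lipschitz surjections $\beta_i:I\to I$, converging uniformly to the identity, such that $\tilde f_i=\beta_i\circ f_i$ satisfies*
$$\|\nabla\tilde f_i-\nabla f_i\|_2\to0,\qquad\limsup_i\|\nabla\tilde f_i\|_p<\infty\quad\text{for all }2\le p<\infty .$$
*In case (T), we extend $\beta_i$ by $\beta_i(t+1)=\beta_i(t)+1$.*

*Proof.* Let $T_i$ be the set of $t$ where $a_i(t)\le\sup a+1$ and the ratio is at most $2$ for $q=1,\dots,q_i$. If $q_i\to\infty$ slowly enough, then $|I\setminus T_i|\to0$. On $T_i$ we have $\int_{\Sigma_t}e^{qv}\le C_q$ for $q\le q_i$. Take $\beta_i'=|I|\,1_{T_i}/|T_i|$. The coarea formula gives
$$\int|\nabla\tilde f_i|^{q+1}=\int_I(\beta_i')^{q+1}\int_{\Sigma_t}e^{qv}\le C_q',\qquad\int|\nabla\tilde f_i-\nabla f_i|^2=\int_I(\beta_i'-1)^2a_i\to0 .\qquad∎$$

To obtain convergence in measure from Lemma 2, we always argue as follows. Suppose the quantities required to be small tend to zero in $L^1(I)$, and those required to be bounded are bounded in $L^1(I)$. If a conclusion failed by a fixed amount on sets of fixed measure, Chebyshev's inequality would select levels $t_i$ in these sets that contradict Lemma 2.

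## 4. Excision and the distances $d_p$

Let $U:M\to X$ be smooth and proper, with $\partial M=\emptyset$. Let $V\subset M$ be open, with compact complement and piecewise smooth boundary. Suppose that on $V$ the map $U$ preserves orientation and $|U^*g_X-g|\le1/10$.

The multiplicity $n(y)=\#(V\cap U^{-1}(y))$ is locally constant off $S=U(\partial V)$. By Stokes' theorem, $\int n\operatorname{div}Y=\int_{\partial V}U^*(\iota_Y\mathrm{vol})$ for compactly supported vector fields $Y$. Hence
$$|Dn|(X)\le2|\partial V| .\tag{6}$$

**Lemma 4.** *Suppose $|\partial V_i|\to0$, $\sup_{V_i}|U_i^*g_X-g_i|\to0$ and $\|n_i-1\|_{L^1}\to0$. Then there are $\Omega_i\subset V_i$ with compact complement that satisfy (a) and $|V_i\setminus\Omega_i|\to0$. For large $i$, all $p>3$, all locally Lipschitz $\psi$ and all $x,y\in\Omega_i$,*
$$|\psi(x)-\psi(y)|\le C_p\operatorname{dist}(U_ix,U_iy)^{1-3/p}\,\|\nabla\psi\|_{L^p(V_i)} .\tag{7}$$

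*Proof.* Let $W=\{n=1\}\setminus S$, and identify it with its preimage in $V$. It is open, $\partial W\subset S$, and $|X\setminus W|\to0$.

Fix a small absolute constant $\epsilon$. Let $S^*$ consist of $S$ and all points $y$ with $|S\cap\bar B(y,r)|\ge\epsilon r^2$ for some $r>0$. This set is compact. By Vitali's lemma and the definition of Hausdorff measure, finitely many open balls with $\sum r_k^2\le C|\partial V|$ cover it. Let $\Omega$ be $W$ minus the corresponding closed balls. Its boundary lies on their spheres. This gives (a), and
$$|V\setminus\Omega|\le C\|n-1\|_{L^1}+C\sum r_k^3\to0 .$$

Now let $B=B(x,r)$ with $x\in\Omega$. On a torus, take $r$ below the injectivity radius. For a fixed vector $z$ with $|z|\le2r$, the points $y$ for which $[y,y+z]$ meets $S\cap B$ have volume at most $C\epsilon r^3$. So the proportion of pairs in $B\times B$ whose segment meets $S$ is at most $C\epsilon$.

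It follows that $\vartheta(r)=|W\cap B|/|B|$ satisfies $\vartheta(1-\vartheta)\le C\epsilon$. Since $\vartheta$ is continuous and $\vartheta(0+)=1$, we get $\vartheta\ge1-C\epsilon$. Thus all but a proportion $C\epsilon$ of the segments lie in $W$.

Integrating along these segments, the average of $|\psi(y)-\psi(y')|$ over the corresponding pairs is at most $Cr^{-2}\int_{B\cap W}|\nabla\psi|$. By the inequalities of Hölder and Chebyshev, there is a constant $c_B$ with
$$|\psi-c_B|\le Cr^{1-3/p}\|\nabla\psi\|_{L^p(V)}\quad\text{on at least 99 percent of }B .$$
For nested balls whose radii have ratio $2$, these subsets intersect. Also $c_{B(x,r)}\to\psi(x)$ as $r\to0$. Summing over dyadic balls around $x$ and around $y$ proves (7). On a torus, distant points are joined by boundedly many short steps between points of $\Omega$. ∎

**Lemma 5.** *Suppose (a) and (7) hold. Suppose (b) holds with convergence in measure on $\Omega_i$ in place of uniform convergence. If $X=\mathbb R^3$, suppose this also for every sequence of translates of the $U_i$. Then (b) holds, for the translates as well, and (c) holds.*

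*Proof.* By (7), the functions $\phi_i-\phi\circ U_i$ are uniformly Hölder on $U_i(\Omega_i)$. They tend to zero in measure, and $|X\setminus U_i(\Omega_i)|\to0$. So they tend to zero uniformly, which is (b).

Suppose $x_i,y_i\in\Omega_i$ satisfy $U_ix_i\to x$ and $U_iy_i\to y$. The supremum defining $d_p^X$ may be taken over $C_c^\infty(X)$. So (b) gives
$$\liminf d_p^{M_i}(x_i,y_i)\ge d_p^X(x,y).$$

Conversely, let $\|\nabla\psi_i\|_p\le1$ and $\psi_i(x_i)=0$. By (7), the functions $\psi_i\circ U_i^{-1}$ have uniformly Hölder extensions to $X$. These subconverge locally uniformly to some $\psi$. Since $|\partial\Omega_i|\to0$, the fields $1_{U_i(\Omega_i)}\nabla(\psi_i\circ U_i^{-1})$ converge to $\nabla\psi$ as distributions. So $\|\nabla\psi\|_p\le1$, and
$$\limsup d_p^{M_i}(x_i,y_i)\le d_p^X(x,y).$$

In $\mathbb R^3$ we translate so that $U_ix_i=0$. The only remaining case is $|U_iy_i|\to\infty$. Since $p>3$, there are $\phi\in C_c^\infty$ with $\phi(0)=1$ and $\|\nabla\phi\|_p$ arbitrarily small. Then (b) gives $d_p^{M_i}(x_i,y_i)\to\infty$. ∎

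## 5. Proof of Theorem A

Every harmonic one-form $\alpha$ on a three-torus satisfies Stern's inequality [St]:
$$\int\frac{|\nabla\alpha|^2}{|\alpha|}\le\int R^-|\alpha| .\tag{8}$$
For integral classes this is his formula. Each component of a regular level has positive flux, so it is homologically nontrivial and is not a sphere. Scaling and Fatou's lemma give (8) for real classes.

Let $\alpha^1,\alpha^2,\alpha^3$ be the harmonic representatives of the basis in (N3). They define a homotopy equivalence $U:M\to\mathbb R^3/\mathbb Z^3$. Orient $M$ so that $U$ has degree one. By (N2) and the coarea formula, $\int|\alpha^j|\ge1/\Lambda$. So $\Lambda^{-3}\le\|\alpha^j\|_2^2\le\Lambda^2$.

**Step 1: higher integrability.** Fix $\alpha=\alpha^j$ and put $b=\|\alpha\|_2^2$. We may assume that $b$ converges. Apply Section 2 with $w$ a primitive of $\alpha$ on the associated cyclic cover.

The function $f-w$ descends to $M$, so $\int\langle\nabla w,\nabla(f-w)\rangle=0$. Hence (4) becomes
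$$\int_0^1\delta+\tfrac34\int(f-w)^2|\nabla f|+\|df-\alpha\|_2^2=\tfrac12\int R^-|\nabla f|\le\tfrac12\|R^-\|_2\big(\Lambda+\|df-\alpha\|_2\big).$$
Every term on the left tends to zero. By the coarea formula,
$$\int_0^1\Big(\delta(t)+\int_{\Sigma_t}|Q|+\int_{\Sigma_t}|\partial_\nu(f-w)|\Big)dt\to0 .\tag{9}$$
The surface $\Sigma_t$ is homologous to a level of the harmonic function $w$, so $\int_{\Sigma_t}\partial_\nu w=b$. Therefore $\int_{\Sigma_t}e^v-b\to0$ in $L^1(0,1)$.

Each $\Sigma_t$ is disjoint from its translates, so it embeds in $M$ and has area at least $1/\Lambda$. If $\delta(t)<4\pi$, it is a torus. It then injects on fundamental groups, because it maps to $T^2$ with degree one. So $\zeta=\sum_k|\alpha^k|$ has integral at least $1$ on each of its noncontractible loops. Also
$$\int_0^1\int_{\Sigma_t}\zeta=\int_M\zeta\,|\nabla f|\le C .$$

By (2), (3) and (9), Lemmas 2 and 3 apply. Doing this for each $j$, we get a Lipschitz map $F=(\tilde f^1,\tilde f^2,\tilde f^3)$, homotopic to $U$, with
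$$\|dF-dU\|_2\to0,\qquad\limsup\|dF\|_p<\infty\quad\text{for all }p<\infty .\tag{10}$$

**Step 2: a Poincaré inequality.** We claim that if smooth functions $\xi_i$ satisfy $|\xi_i|\le1$ and $\|\nabla\xi_i\|_2\to0$, then there are constants $c_i$, depending on $j$, with
$$\int_M|\xi_i-c_i|\,|\alpha^j|^2\to0 .\tag{11}$$

Indeed, $\int_0^1\int_{\Sigma_t}|\nabla\xi|^2e^{-v}\le\|\nabla\xi\|_2^2$. By Lemma 2 there are numbers $c(t)\in[-1,1]$ such that $\int_{\Sigma_t}|\xi-c(t)|e^v\to0$ in measure in $t$.

Put $\Phi(t)=\int_{\Sigma_t}\xi\,\partial_\nu w$. By (9), $\Phi(t)-b\,c(t)\to0$ in measure. By the divergence theorem,
$$|\Phi(t)-\Phi(0)|\le\|\nabla\xi\|_2\|\alpha\|_2\to0 .$$
So $c(t)$ may be replaced by the single constant $c_i=\Phi(0)/b$. The functions $t\mapsto\int_{\Sigma_t}e^v$ are uniformly integrable. Integrating in $t$ gives $\int|\xi-c_i||\nabla f|^2\to0$, and (11) follows.

**Step 3: the flat limit.** Let $\Theta=(G,J)$, where $G_{jk}=\langle\alpha^j,\alpha^k\rangle$ and $J=*(\alpha^1\wedge\alpha^2\wedge\alpha^3)$. Note that $J^2=\det G$.

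The measures $\Theta_*\mathrm{vol}$ have bounded mass and are tight, so they subconverge to a measure $\mu$. By (10), using $dF$ in place of $dU$ gives the same limit, with convergence of all moments. Since $F$ has degree one,
$$\int J\,d\mu=1 .$$

If $\Xi$ is smooth with compact support, then (8) gives $\|\nabla(\Xi\circ\Theta)\|_2\to0$. By (11), every such $\Xi$ is constant almost everywhere for the measure $G_{jj}\mu$. So each $G_{jj}\mu$ is concentrated at one point.

The measure $\mu$ charges $\{J>0\}$, where all the $G_{jj}$ are positive. So the three points coincide, and
$$\mu=J_0^{-1}\delta_{\Theta_0}+c\,\delta_0,\qquad\Theta_0=(G_0,J_0),\quad J_0>0,\quad c\ge0 .\tag{12}$$
Give $X=\mathbb R^3/\mathbb Z^3$ the flat metric $G_0^{-1}$. Its volume is $J_0^{-1}$.

Put $\theta=|\Theta-\Theta_0|$. By (8) and (N1), $\int_{\{\theta<1\}}|\nabla\theta|\to0$. By the coarea formula, we can choose regular values $s_i\to0$ slowly enough that $V_i=\{\theta<s_i\}$ satisfies $|\partial V_i|\to0$ and $|V_i|\to|X|$. The multiplicity $n_i$ then has mean tending to $1$. By (6) and the Poincaré inequality on $X$, $\|n_i-1\|_1\to0$. Lemma 4 provides $\Omega_i$.

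By (12), $dU\to0$ in measure on $M\setminus\Omega$. With (10), this gives
$$\|dF-1_\Omega\,dU\|_p\to0\qquad\text{for all }p<\infty ,$$
which is the assertion about $F_i$. Apply (7) to the $\mathbb R^3$-valued function $F-U$. After translating $F$, it tends to zero uniformly on $\Omega$. So $\phi_i=\phi\circ F_i$ satisfies (b), and Lemma 5 gives (c). ∎

## 6. Proof of Theorem B

We may assume $m_i>0$.

**Step 0: filling the boundary.** An exterior region $M$ is $\mathbb R^3$ minus finitely many balls, and its boundary is stable [HI, Lemma 4.1]. Also $|\partial M|\le16\pi m^2$ [Br]. We extend $M$ to an asymptotically flat $\hat M\cong\mathbb R^3$ with $R\ge0$. The mass, and the metric on $M$ in the $C^0$ norm, will change arbitrarily little.

Write the metric of a boundary sphere as $e^{2h}\gamma_0$ with $\gamma_0$ round. By stability, the form $\int|\nabla\varphi|^2+K\varphi^2$ is nonnegative. For $e^{2(1-\epsilon)h}\gamma_0$ this form is a convex combination of the original form and the round one, so it is positive definite.

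Extend $h$ to $M$ with compact support and zero normal derivative. The metric $e^{-2\epsilon h}g$ has minimal boundary and $R^-\le C\epsilon$. To each boundary sphere attach the collar of Mantoulidis and Schoen [MS, §1]. It has positive scalar curvature and minimal slices, and it ends in a round sphere. Cap it with a hemisphere. Smooth the corners as in [Mi]. The smoothing is arbitrarily small in $C^0$ and adds an arbitrarily small $L^2$ term to $R^-$.

Choose a smooth compactly supported $\rho\ge R^-$ of the form $\rho_1+\rho_2$. Here $0\le\rho_1\le C\epsilon$ is supported in a fixed compact subset of $M$, and $\rho_2\geq0$ is as small in $L^2$ as we wish once $\epsilon$ is fixed. Solve $-8\Delta\psi=2\rho$ with $\psi\to0$ at infinity.

Stampacchia's truncation argument bounds the contribution of $\rho_1$ to $\psi$ by $C\epsilon$. It uses only the Sobolev inequality of $M$ and the maximum principle. The contribution of $\rho_2$ is arbitrarily small. Multiplying the metric by $(1+\psi)^4$ therefore gives $R\ge0$, and it changes the mass by a fixed multiple of $\int\rho$.

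If $M\cong\mathbb R^3$, take $\hat M=M$. We work on $\hat M_i$ from now on.

**Step 1: the good region.** This step follows [DS]. Let $U=(u^1,u^2,u^3)$ be the harmonic functions asymptotic to the coordinates. The map $U$ is proper and is a diffeomorphism near infinity. The mass inequality of Bray, Kazaras, Khuri and Stern [BKKS] gives
$$\int\frac{|\nabla^2u^j|^2}{|\nabla u^j|}\le16\pi m .$$
Define $\Theta$ as in Section 5, with $\alpha^j=du^j$. Put $\theta=|\Theta-(\mathrm{Id},1)|$, which tends to zero at infinity.

For regular values $s<\epsilon:=m^{1/4}$, let $n_s$ be the multiplicity of $U$ on $\{\theta<s\}$, and set
$$a(s)=|\{\theta=s\}|,\qquad e(s)=\int_{\{\theta=s\}}|\nabla\theta|,\qquad k(s)=\int_{\mathbb R^3}(n_s-1).$$
Then $\int_0^\epsilon e\le Cm$. The function $k$ is nondecreasing, and $a^2\le2k'e$ almost everywhere. Since $n_s-1$ is integer valued with compact support, (6) and the Sobolev inequality give
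$$|k|\le\int|n_s-1|^{3/2}\le Ca^{3/2}.\tag{13}$$
If $a_0=\operatorname{ess\,inf}a$ is positive, then
$$\epsilon^2\le\int_0^\epsilon e\int_0^\epsilon\frac1e\le Cm\int_{\mathbb R}\frac{dk}{a_0^2+|k|^{4/3}}=Cm\,a_0^{-1/2}.$$
So in any case $a_0\le Cm$.

Choose $s$ with $a(s)\le2Cm$ whose level is transverse to $\partial M$. Put $V=\{\theta<s\}\cap\operatorname{int}M$. Then $|\partial V|\to0$, and $\|n-1\|_1\to0$ as in (13). Lemma 4 provides $\Omega\subset V$.

Integrate $\operatorname{div}(\bar u\nabla u^j)$ over the compact set $\hat M\setminus V$, where $\bar u$ is $u^j-z^j$ truncated to $[-L,L]$. This bounds the energy of $u^j$ on $\{|u^j-z^j|<L\}\setminus V$ by $2L|\partial V|$. Since $|V\setminus\Omega|\to0$, for each fixed $L$ we get
$$\sup_{z\in\mathbb R^3}\int_{\{|U-z|<L\}\setminus\Omega}|dU|^2\to0 .\tag{14}$$
Everything below applies equally to any translates of the $U_i$.

**Step 2: almost round bubbles.** Let $r$ be the distance from a fixed point of $\mathbb R^3$, let $B_t=\{r<t\}$, and fix $I=[r_1,r_2]\subset(0,\infty)$.

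Choose $Y=\kappa(r)\partial_r$ with $\kappa\in C_c^\infty(0,\infty)$, $0\le\kappa\le1$, and $\kappa=1$ near $I$. Choose a smooth nondecreasing $\varrho(r)$ that equals $r$ near $I$ and is constant near $0$ and near $\infty$. Put $w_0=\varrho-\operatorname{div}Y$. Near $I$ it equals $r-2/r$.

For $t\in I$, the Euclidean functional $\mathcal F^0_t$ associated with $w_0$ satisfies
$$\mathcal F^0_t(E)-\mathcal F^0_t(B_t)=\Big(\operatorname{Per}(E)-\int_E\operatorname{div}Y\Big)+\int_{E\triangle B_t}|\varrho-t| ,\tag{15}$$
and both terms on the right are nonnegative.

Apply Section 2 with $w=w_0\circ U$. For $E\subset\hat M$ write $E^*=U(E\cap\Omega)$. The errors in this step are uniform in $t\in I$. Comparing $E_t$ with $(E_t\setminus\Omega)\cup(\Omega\cap U^{-1}B_t)$ and using (a) gives
$$\operatorname{Per}(E_t;\Omega)+\int_{\Omega\cap(E_t\triangle\{w<t\})}|w-t|\le\mathcal F^0_t(B_t)+o(1).$$
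Hence $\mathcal F_t^0(E_t^*)\le\mathcal F^0_t(B_t)+o(1)$, and (15) gives $|E_t^*\triangle B_t|\to0$. Substituting back, $\operatorname{Per}(E_t;\Omega)\le4\pi t^2+o(1)$.

The components $C$ of $E_t$ therefore satisfy $\sum\operatorname{Per}(C^*)\le4\pi t^2+o(1)$. By the Euclidean isoperimetric inequality,
$$\sum|C^*|^{2/3}\le|B_t|^{2/3}+o(1),\qquad\text{while}\quad\sum|C^*|\to|B_t| .$$
So one component $C_t$ has $|C_t^*\triangle B_t|\to0$. For large $i$ any two of these intersect, so they increase with $t$.

Use these components to define $D_t$, $\Sigma_t$ and $f$. The bounded set $D_t^*$ contains $C_t^*$ and has perimeter at most $4\pi t^2+o(1)$. The isoperimetric inequality now gives
$$|D_t^*\triangle B_t|\to0,\qquad|\Sigma_t|\ge4\pi t^2-o(1).\tag{16}$$

**Step 3: passing to the limit in the first-order identity.** Identity (4) reads
$$\int_I\delta+\tfrac34\int(f-w)^2|\nabla f|+\int|\nabla f|^2=4\pi|I|+\int\langle\nabla f,\nabla w\rangle .\tag{17}$$
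Let $f_0$ be $r$ truncated to $I$. For the Euclidean pair $(f_0,w_0)$ we have, on $\partial B_t$,
$$Q=3t^{-2}+1-(1+2t^{-2})=t^{-2}.$$
So this pair satisfies (17) with $\delta=0$.

By (14), $\|\nabla w\|_2$ is bounded. By (17), so is $\|\nabla f\|_2$. Identify $\Omega$ with $U(\Omega)$. By (16), $\int_\Omega|f-f_0|\to0$. Since $|\partial\Omega|\to0$, it follows that $1_\Omega\nabla f\rightharpoonup\nabla f_0$ in $L^2(\mathbb R^3)$. Likewise $1_\Omega(f-w)^2\nabla f\rightharpoonup(f_0-w_0)^2\nabla f_0$.

By (14), the right side of (17) converges to its Euclidean value. Each term on the left has lower limit at least its Euclidean value, even if the spatial integrals are restricted to $\Omega$. So each term converges to that value, and the contributions from outside $\Omega$ tend to zero. In particular,
$$\int_I\delta\to0,\qquad\|df-1_\Omega\,d(f_0\circ U)\|_{L^2(\hat M)}\to0 .$$

The nonnegative integrand $(f-w)^2|\nabla f|$ converges in measure on $\Omega$, and its integral converges. So it converges in $L^1$. Therefore
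$$\int_I\int_{\Sigma_t}|Q-t^{-2}e^v|=\int\Big|\tfrac34(f-w)^2|\nabla f|+\langle\nabla f,\nabla(f-w)\rangle-f^{-2}|\nabla f|^2\Big|\to0 ,$$
because the last integrand vanishes for $(f_0,w_0)$.

By (3), $\int_{\Sigma_t}e^v\to4\pi t^2$ in $L^1(I)$, and $\Sigma_t$ is a sphere whenever $\delta(t)<4\pi$. So Lemmas 2 and 3 apply, with $\lambda=t^{-2}$. By interpolation, the resulting functions $\tilde f$ satisfy
$$\|d\tilde f-1_\Omega\,d(f_0\circ U)\|_{L^p(\hat M)}\to0\qquad\text{for all }2\le p<\infty .\tag{18}$$
Also $\tilde f-f_0\circ U\to0$ in measure on $\Omega$.

**Step 4: general test functions.** Let $\phi\in C_c^\infty(\mathbb R^3)$. Choose four affinely independent points outside its support. Choose $I$ whose interior contains all distances from these points to the support. Let $f_0^1,\dots,f_0^4$ be the four truncated distance functions.

A point of $\mathbb R^3$ is an affine function of its four squared distances. Multiplying by a cutoff supported in the interior of $I^4$, we can therefore write $\phi=\Psi(f_0^1,\dots,f_0^4)$ with $\Psi\in C_c^\infty(\mathbb R^4)$.

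Put $\phi_i=\Psi(\tilde f^1,\dots,\tilde f^4)$ and restrict it to $M_i$. By (18) and the chain rule, these functions satisfy the hypothesis of Lemma 5. Since $V_i\subset M_i$, and Step 0 changed the metric there by a factor $1+o(1)$, Lemma 5 applies to $(M_i,g_i)$. ∎

## 7. Proof of Theorem C

**Step 1: the normalization is automatic for tori.** The isoperimetric bound gives uniform Sobolev–Poincaré inequalities
$$\inf_c\|\xi-c\|_{3/2}\le C\|\nabla\xi\|_1,\qquad\inf_c\|\xi-c\|_6\le C\|\nabla\xi\|_2 .$$
Let $e$ be a harmonic form with $\|e\|_2=1$. By (8), $\|\nabla|e|^{1/2}\|_2\to0$. Hence $|e|\to1$ in $L^3$, uniformly in $e$.

Take an $L^2$-orthonormal basis $e^1,e^2,e^3$ of harmonic forms. By polarization, its pointwise Gram matrix tends to the identity in $L^{3/2}$. So its Jacobian satisfies $|J|\to1$ in $L^1$. Apply the Poincaré inequality to a compactly supported function of $(G,J)$ that equals $J$ near $(\mathrm{Id},\pm1)$. Together with (8), this gives $|\int J|\to1$. The $L^2$ covolume of the lattice $H^1(M;\mathbb Z)$ equals $|\int J|^{-1}$, so it tends to $1$.

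Let $\alpha=du$ be a nonzero integral harmonic form, with $u:M\to\mathbb R/\mathbb Z$. Put $b=\|\alpha\|_2$ and $z=e^{2\pi\sqrt{-1}\,u}$. Harmonicity gives $\int z|\alpha|^2=0$, so $\int z\to0$. The Poincaré inequality for $z$ then gives $b\ge c$. Mahler's compactness theorem yields (N3).

For (N2), let $S$ be a surface dual to $\alpha$. There is a function $\xi$ of mean zero with $d\xi=\alpha$ off $S$ and a unit jump across $S$. It satisfies $\|\xi\|_1\le C(b+|S|)$. So for $L=10C(b+|S|)$, the set $\{|\xi|<L\}$ has volume at least $9/10$.

Let $\eta$ be a cutoff function of $|\alpha|/b$, equal to $1$ on $[0,2]$ and to $0$ beyond $3$. By (8), $\|\nabla\eta\|_2\to0$. Truncate $\xi$ to $[-L,L]$ and integrate by parts against $\eta\alpha$. For large $i$,
$$\tfrac12b^2\le\int_{\{|\xi|<L\}}\eta|\alpha|^2\le3b|S|+3bL\|\nabla\eta\|_1 .$$
Thus $|S|\ge b/10\ge c/10$, and Theorem A applies.

**Step 2: the removed set is negligible.** In both cases, $Z_i=M_i\setminus\Omega_i$ has $|Z_i|\to0$, by (a) and the isoperimetric bound. By Stampacchia's truncation argument, that bound also gives
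$$\sup|\psi|\le C|Z_i|^{1/3-1/p}\|\nabla\psi\|_p\qquad\text{whenever }\psi=0\text{ on }\Omega_i .\tag{19}$$
In view of (a) and (c), it suffices to show that $\sup_xd_p(x,\Omega_i)\to0$.

Suppose not. By connectedness, along a subsequence there are points $x_i$ with $d_p(x_i,\Omega_i)=r$ for a fixed $r>0$. Choose $y_i\in\Omega_i$ with $d_p(x_i,y_i)\le2r$.

On a torus, let $\phi$ and $\phi_i$ be the constant $2r$. In $\mathbb R^3$, translate so that $U_iy_i=0$. Take $\phi\in C_c^\infty$ with $\phi(0)=2r$ and $\|\nabla\phi\|_p<1/4$, and let $\phi_i$ be given by (b). In both cases, for large $i$, we have $\phi_i(x_i)\ge r$, and $\phi_i\le r/2$ on $\Omega_i\setminus U_i^{-1}(\operatorname{supp}\phi)$.

By (c), the rest of $\Omega_i$ is covered by boundedly many $d_p$-balls of radius $r/2$, with centres $z_k\in\Omega_i$. Choose $\psi_k$ with $\|\nabla\psi_k\|_p\le1$, $\psi_k(z_k)=0$ and $\psi_k(x_i)\ge3r/4$. Then
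$$\psi=\big(\min(\phi_i,\min_k\psi_k)-r/2\big)_+$$
vanishes on $\Omega_i$, has bounded gradient in $L^p$, and is at least $r/4$ at $x_i$. This contradicts (19). ∎

## References

[ABK] B. Allen, E. Bryden, D. Kazaras, *Stability of the positive mass theorem and torus rigidity theorems under integral curvature bounds*, arXiv:2210.04340.

[BC] E. Bryden, L. Chen, *Stability for a class of three-tori with small negative scalar curvature*, arXiv:2404.12795.

[BKKS] H. Bray, D. Kazaras, M. Khuri, D. Stern, *Harmonic functions and the mass of 3-dimensional asymptotically flat Riemannian manifolds*, J. Geom. Anal. 32 (2022).

[BM] H. Brezis, F. Merle, *Uniform estimates and blow-up behavior for solutions of $-\Delta u=V(x)e^u$ in two dimensions*, Comm. Partial Differential Equations 16 (1991).

[Br] H. Bray, *Proof of the Riemannian Penrose inequality using the positive mass theorem*, J. Differential Geom. 59 (2001).

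[BX] E. Bryden, Z. Xie, *Torus and positive mass stability for metrics with Ricci curvature lower bound*, arXiv:2608.09067.

[CL] W. Chen, C. Li, *Classification of solutions of some nonlinear elliptic equations*, Duke Math. J. 63 (1991).

[DS] C. Dong, A. Song, *Stability of Euclidean 3-space for the positive mass theorem*, Invent. Math. 239 (2025).

[G] M. Gromov, *Dirac and Plateau billiards in domains with corners*, Cent. Eur. J. Math. 12 (2014).

[HI] G. Huisken, T. Ilmanen, *The inverse mean curvature flow and the Riemannian Penrose inequality*, J. Differential Geom. 59 (2001).

[KKL] D. Kazaras, M. Khuri, D. Lee, *Stability of the positive mass theorem under Ricci curvature lower bounds*, Math. Res. Lett. (2024).

[KX1] D. Kazaras, K. Xu, *Drawstrings and flexibility in the Geroch conjecture*, arXiv:2309.03756.

[KX2] D. Kazaras, K. Xu, *Codimension 2 drawstrings with scalar curvature lower bounds*, arXiv:2501.09149.

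[LNN] M.-C. Lee, A. Naber, R. Neumayer, *$d_p$-convergence and $\epsilon$-regularity theorems for entropy and scalar curvature lower bounds*, Geom. Topol. 27 (2023).

[Ma] F. Maggi, *Sets of Finite Perimeter and Geometric Variational Problems*, Cambridge University Press, 2012.

[Mi] P. Miao, *Positive mass theorem on manifolds admitting corners along a hypersurface*, Adv. Theor. Math. Phys. 6 (2002).

[MS] C. Mantoulidis, R. Schoen, *On the Bartnik mass of apparent horizons*, Class. Quantum Grav. 32 (2015).

[MY1] L. Mazurowski, X. Yao, *Scalar curvature lower bounds and convergence in measure*, arXiv:2609.34141.

[MY2] L. Mazurowski, X. Yao, *Scalar curvature under weak limits of manifolds*, arXiv:2605.03136.

[So1] C. Sormani et al., *Conjectures on convergence and scalar curvature*, arXiv:2103.10093.

[So2] C. Sormani, *Geometric stability of the Schoen–Yau zero mass theorem*, arXiv:2604.17599.

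[St] D. Stern, *Scalar curvature and harmonic maps to $S^1$*, J. Differential Geom. 122 (2022).

[WZ] G. Wang, Y. Zhang, *Stability of the Riemannian positive mass theorem in all dimensions*, arXiv:2609.01540.
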